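\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{hypothesis}[thm]{Hypothesis}
\newtheorem{question}[thm]{Question}
\newtheorem{remark}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\K}{\mathbf{K}}
\newcommand{\Ks}{\K^{\theta\text{-sat}}}
\newcommand{\C}{\mathfrak{C}}
\newcommand{\Sat}{\mathcal{S}}
\newcommand{\LS}{\operatorname{LS}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\ind}{\downarrow}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\dF}{\partial F}

\title[The main gap in tame superstable AECs]{The main gap in tame superstable abstract elementary classes}
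\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Shelah showed that the $\aleph_\epsilon$-saturated models of a superstable first-order theory either are as numerous as possible or are classified by well-founded trees of small models. We prove the corresponding dichotomy, in ZFC, for tame abstract elementary classes (AECs):

\begin{thm}
Let $\K$ be a tame superstable AEC with a monster model. There is a cardinal $\theta$ such that either $\K$ has $2^\lambda$ nonisomorphic $\theta$-saturated models in every $\lambda\ge\theta^{++}$, or every $\theta$-saturated model is prime and minimal over an independent tree of models of size $\theta$, and these trees are well-founded of bounded rank.
\end{thm}

The main step shows that finite independent systems of saturated models of size $\theta$ have unique amalgams and prime models, in every dimension. This step uses no categoricity, no bound on the number of models, no weak diamond, and no large cardinal.
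\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and history}

Categoricity is the first test problem of classification theory. The larger goal is the \emph{main gap}: a class should either have a structure theory or have the maximal number of models. Shelah first proved such a theorem for the $\aleph_\epsilon$-saturated models of a superstable theory \cite{Sh82}. Outside first-order logic there are versions for excellent atomic classes \cite{GH} and for homogeneous model theory \cite{HS,GL}. Grossberg and Lessmann \cite{GL} also prove a decomposition theorem from axioms that postulate independence, prime models and regular types.

For abstract elementary classes (AECs), the difficulty is to obtain prime models. In a tame AEC with amalgamation, Vasey \cite{Va17} used orthogonality calculus to transfer categoricity from a successor. To start from a limit cardinal he had to assume either primes or the weak generalized continuum hypothesis (WGCH). Shelah and Vasey \cite{SV} derived primes from multidimensional amalgamation, or \emph{excellence}, which they obtained from WGCH or from a strongly compact cardinal. They left open whether excellence can be proven in ZFC, and they proposed a main gap theorem as future work. Recently OpenAI \cite{OAI} gave a ZFC proof of the eventual categoricity conjecture. That work concerns classes categorical in unboundedly many cardinals, and so does not answer the following.

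\begin{question}\label{q}
Let $\K$ be a tame superstable AEC with a monster model.
\begin{enumerate}
\item Do finite independent systems of saturated models have unique amalgams and prime models?
\item Do the sufficiently saturated models of $\K$ satisfy the main gap?
\end{enumerate}
\end{question}

\subsection{The main gap}

We answer both parts positively in ZFC. Write $I(\lambda,\Ks)$ for the number of $\theta$-saturated models of size $\lambda$, up to isomorphism.

\textbf{Theorem \ref{main}.}
Let $\K$ be a tame superstable AEC with a monster model. There is a cardinal $\theta$ such that one of the following holds.
\begin{enumerate}
\item $I(\lambda,\Ks)=2^\lambda$ for every $\lambda\ge\theta^{++}$.
\item For some $\gamma<(2^\theta)^+$, every $\theta$-saturated model is prime and minimal over an independent tree of models of size $\theta$ of rank at most $\gamma$. The tree determines the model, and $I(\aleph_\alpha,\Ks)\le\beth_{\gamma+1}(|\alpha|+2^\theta)$ for all $\alpha$.
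\end{enumerate}

As in the first-order case, the dividing lines are the dimensional order property and depth.

\subsection{Independent systems}

Most of the work goes into the first part of Question \ref{q}. An \emph{$n$-boundary} is a system of models indexed by the proper subsets of $n$.

\textbf{Theorem \ref{systems}.}
For suitable $\theta$ and every $n\ge1$, independence of $n$-boundaries of saturated models of size $\theta$ can be checked on finite tuples. Isomorphisms between independent $n$-boundaries extend to automorphisms of the monster model, and there is a prime saturated model over every independent $n$-boundary.

Shelah and Vasey gain a dimension by a weak diamond argument. We instead work at strong limit cardinals of cofinality $\omega$ and go around the following cycle. Isolation in dimension $n-1$ determines the types of the small subsets of an $n$-boundary. A pigeonhole argument with Ehrenfeucht--Mostowski models then determines the type of the whole boundary. Regular types show that independence has finite character, so it survives unions of chains. This lets us build long trees of types, and stability then gives isolation in dimension $n$ at a larger cardinal.

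\subsection{Hypotheses of the main theorem}

For a tame AEC with a monster model, superstability is equivalent to stability in all sufficiently large cardinals \cite{GV,Va18}. Tameness and superstability are used only through Fact \ref{basic}, so the results hold in every AEC with a monster model that satisfies that fact.

Like the theorem of \cite{Sh82}, ours is about sufficiently saturated models. We do not classify the other models of $\K$. The cardinal $\theta$ comes from a Hanf number argument, and we give no explicit bound for it.

\subsection{Application: few models}

Corollary \ref{few} shows that the number of $\theta$-saturated models of size $\lambda$ is either always $1$ or tends to infinity with $\lambda$. In particular we recover the categoricity transfer of \cite{Va17} without the successor, primes or WGCH hypotheses. That special case also follows from \cite{OAI} together with \cite{Va17}.

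\subsection{Notes}

Several ingredients adapt known ideas. Lemma \ref{pattern} is a variant of Shelah's derivation of weak tameness \cite[IV.7.2]{Sh09}. Our independence relation is the coheir of \cite{MS,BG}. The projections of Section \ref{sec-systems} are the Tarski--Vaught property of stable systems \cite{Sh83}, \cite[XII]{Sh90}. The use of domination by regular types to prove continuity goes back to \cite[III]{Sh09}. Closed cardinals of cofinality $\omega$, bounded tests for equality of types, isolation, and the lifting of boundary maps also appear in \cite{OAI}, for categorical classes. We use no result of that paper or of \cite{SV}. Part 2 follows the plan of \cite{Sh82}.

The reader should know the basics of AECs \cite{Ba}. Hypothesis \ref{hyp} is in force throughout.

\part{Independent systems}

\section{Background}

\begin{hypothesis}\label{hyp}
$\K$ is an AEC with amalgamation, joint embedding and no maximal models. For some $\mu\ge\LS(\K)$ it is $\mu$-tame and $\mu$-superstable in the sense of \cite[Definition 7.1]{Va17}.
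\end{hypothesis}

We work in a monster model $\C$, write $\le$ for $\le_\K$, and identify a model with its universe. The letters $a,b,c,d,e,x$ usually denote tuples, possibly infinite. Types are Galois types: $a\equiv_Bb$ means that an automorphism of $\C$ fixes $B$ pointwise and sends $a$ to $b$. A map is \emph{elementary} if it extends to an automorphism. The union of a chain of elementary maps is elementary when their domains are models, but not in general.

A $\lambda$-saturated model realizes every type of length $<\lambda$ over a subset of size $<\lambda$. Two saturated models of size $\lambda$ are isomorphic over any common subset of size $<\lambda$.

\begin{fact}\label{basic}
There is $\chi\ge\LS(\K)$ such that:
\begin{enumerate}
\item $\K$ is stable in every $\lambda\ge\chi$. If $|M|>\chi$, the limit models over $M$ of size $|M|$ are saturated and isomorphic over $M$.
\item For $\lambda>\chi$, the $\lambda$-saturated models form an AEC with L\"owenheim--Skolem number $\lambda$.
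\item There is a blueprint $\Phi$ with vocabulary of size at most $\chi$ such that $F(I):=\operatorname{EM}_{\tau(\K)}(I,\Phi)$ is saturated for every linear order $I$ with $|I|>\chi$.
\item For $\kappa\ge\chi$ there is a cardinal $o(\kappa)\ge\kappa$ for which there are no tuples $(a_\alpha,b_\alpha)_{\alpha<o(\kappa)}$ of length at most $\kappa$ and set of types $\Gamma$ with $\tp(a_\alpha b_\beta)\in\Gamma\iff\beta\le\alpha$.
\end{enumerate}
\end{fact}

For (1) and (2) see \cite{BV} and \cite[Section 7]{Va17}. Item (3) is the uniform solvability theorem of \cite{GV}. Counting terms, it shows that for $\lambda,\kappa\ge\chi$ there are at most $\lambda^\kappa$ types of length $\kappa$ over a set of size $\lambda$. This implies (4), the failure of the \emph{order property} \cite[Section 4]{Sh99}. We take $o$ to be monotone.

\begin{fact}[II.1.16 in \cite{Sh09}]\label{univ}
If $(M_i)_{i\le\lambda}$ is increasing continuous in $\K_\lambda$ and each $M_{i+1}$ realizes all $1$-types over $M_i$, then $M_\lambda$ is universal over $M_0$.
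\end{fact}

\begin{notation}
Let $n\ge1$. An \emph{$n$-colored order} is a linear order $I$ whose points are colored by proper subsets of $n$. Let $I_u$ be the set of points whose color is contained in $u$, and let $\dF(I)=\bigcup_{u\subsetneq n}F(I_u)$. For $n=1$ this is $F(I)$.

We call $I$ \emph{$\mu$-rich} if it is dense and every $n$-colored order of size at most $\mu$ embeds into each nonempty open interval. Let $Q_\mu$ be a $\mu^+$-saturated $n$-colored order of size $2^\mu$ without endpoints in which each color is dense. For a well-order $X$, let $Q_\mu[X]$ be the sum of $X$ copies of $Q_\mu$, called \emph{blocks}.
\end{notation}

\section{Types of long tuples}

In this section $\kappa\ge\chi$. Since $F(I+\lambda)$ is saturated for large $\lambda$, any given set may be assumed, over $F(I)$, to lie in $F(I+\lambda)$.

\begin{lem}\label{pattern}
There is $\kappa'\ge\kappa$ with the following property. If $I$ is a $\kappa'$-rich $n$-colored order, and $c,d$ have length at most $\kappa$ and the same type over every subset of $\dF(I)$ of size at most $\kappa'$, then $c\equiv_{\dF(I)}d$.
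\end{lem}
\begin{proof}
Let $I$ be dense, and let $cd$ be given by terms on a set $S\sub I+\lambda$ of size at most $\kappa$. The set $S$ divides $I\sm S$ into at most $2^\kappa$ convex pieces. Add the one-point pieces to $S$, so that each remaining piece contains an interval. The \emph{pattern} of this situation consists of $n$, the terms, the order $S$ with the colors on $S\cap I$, and the set of cuts of $S$ occupied by a remaining piece.

There is only a set of patterns. For each pattern that occurs with $c\not\equiv_{\dF(I)}d$, fix an example with $|I|$ least. Let $\kappa'\ge\kappa$ bound their sizes. If now $I$ is $\kappa'$-rich and $c\not\equiv_{\dF(I)}d$, the example $I_0$ for this pattern embeds into $I$ over $S$. Then $c$ and $d$ differ over the image of $\dF(I_0)$.
\end{proof}

We need a second bound of the same kind. Let $ca$ have length at most $\kappa$ and be given by terms on $S\sub I+\lambda$, with $|S|\le\kappa$. Say that a colored order $Y\supseteq S\cap I$ \emph{decides} $(c,a)$ if the following holds for every colored $Y'\supseteq Y$: computing in $F(Y'+\lambda)$, the type of $c$ over $\dF(Y)a$ determines its type over each $\kappa'$-tuple from $\dF(Y')a$. There is only a set of possibilities for $n$, the terms and $S$. So there is $\kappa^\flat$ such that if some $Y$ decides $(c,a)$, then some $Y$ of size at most $\kappa^\flat$ does.

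\begin{notation}
Fix a monotone function $\kappa\mapsto\kappa^*$ with $\kappa^*\ge2^{\kappa'}+o(\kappa')+\kappa^\flat$.
\end{notation}

A saturated model of size $\lambda\ge\kappa^*$ is isomorphic to $F(Q_{\kappa'}[\lambda])$. So types of length $\kappa$ over it are determined by their restrictions to sets of size $\kappa'$.

\begin{defin}
A set $X$ of tuples \emph{approximates $d$ over $T$ up to $\mu$} if for every $E\sub T$ with $|E|\le\mu$ there is $x\in X$ with $x\equiv_Ed$. A set of elements does so if the set of tuples from it does.
\end{defin}

\begin{lem}\label{witness}
Let $d$ and the members of a family $\mathcal T$ be tuples of length at most $\kappa$, and let $X$ be a set of tuples. Assume that for each $\mathcal T_0\sub\mathcal T$ of size at most $o(\kappa)$, some $x\in X$ satisfies $x\equiv_ed$ for all $e\in\mathcal T_0$. Then there is $X_0\sub X$ of size at most $o(\kappa)$ such that for each $e\in\mathcal T$, some $x\in X_0$ satisfies $x\equiv_ed$.
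\end{lem}
\begin{proof}
Otherwise choose, for $\alpha<o(\kappa)$, first $e_\alpha$ with $x_\beta\not\equiv_{e_\alpha}d$ for all $\beta<\alpha$, and then $x_\alpha$ with $x_\alpha\equiv_{e_\beta}d$ for all $\beta\le\alpha$. The pairs $(x_\alpha d,e_\alpha)$ give the order property.
\end{proof}

A \emph{global type} $p$ is a coherent choice of a type $p|B$ over every set $B$. It is \emph{based on $E$} if it is invariant under the automorphisms fixing $E$. It is \emph{based in} a saturated model $M$ if it is based on a subset of $M$ of size $<|M|$.

\begin{lem}\label{global}
Let $M$ be saturated with $|M|>\kappa^*$, and let $d$ have length at most $\kappa$. Then $\tp(d/M)$ has a unique global extension $[d/M]$ based in $M$. If a set $X$ of tuples from $M$ approximates $d$ over $M$ up to $\kappa^*$, then $[d/M]$ is based on the union of at most $\kappa^*$ members of $X$.
\end{lem}
\begin{proof}
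Suppose two global extensions are based on $E_1$ and $E_2$ in $M$. Every $\kappa'$-tuple is conjugate over $E_1E_2$ to one in $M$. So the extensions agree over all $\kappa'$-tuples, hence over all large saturated models.

For existence let $X$ be as stated; the set of all tuples from $M$ is one choice. Apply Lemma \ref{witness} to the pairs of $\kappa'$-tuples from $M$, and let $E=\bigcup X_0$. For $e\in M^{\kappa'}$, the type $\tp(de)$ is then a function $\Delta$ of $\tp(e/E)$. Every type of length $\kappa'$ over $E$ is in the domain of $\Delta$. Over a saturated $N\supseteq E$ of size $>\kappa^*$, at most one type follows the rule $\Delta$.

It remains to find such a type over arbitrarily large saturated $N\supseteq E$. Indeed, every set can be moved into such an $N$ over $E$, and the resulting types are coherent and invariant by uniqueness. Write $M=F(\lambda)$, and let $S\sub\lambda+\lambda_1$ be a support of size at most $\kappa^*$ for $d$ and $E$. Some convex piece of $\lambda\sm S$ has more than $\kappa'$ points. Lengthen it to an arbitrarily long well-order, turning $\lambda$ into $I$. Any $\kappa'$ points of $I$ can be moved into $\lambda$ by an order-preserving map fixing $S$. So $\tp(d/F(I))$ follows $\Delta$.
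\end{proof}

\begin{lem}\label{tools}
Let $M$ be saturated with $|M|>\kappa^*$.
\begin{enumerate}
\item (Local character) If $d$ is finite and $M$ is the union of a chain of sets $X_i$, then $[d/M]$ is based on a subset of some $X_i$ of size at most $\chi^*$.
\item (Conjugation) If finitely many global types are based both in $M$ and in a saturated $M'$ of the same size, some automorphism fixes them and maps $M$ onto $M'$.
\item Let $N\ge M$ be saturated, and let $d$ have length at most $\kappa$ with $[d/N]=[d/M]$. If a set $X$ of tuples from $M$ approximates $d$ over $M$ up to $\kappa^*$, it does so over $N$ up to $\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) If the chain has cofinality $>\chi^*$, this is clear. Otherwise some $X_i$ approximates $d$ over $M$ up to $\chi^*$, since the union of counterexamples would contradict the saturation of $M$. Apply Lemma \ref{global}.

(2) Each of $M$ and $M'$ is isomorphic, over the bases it contains, to a common saturated extension of the same size.

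(3) Take $X_0$ from Lemma \ref{witness} for the $\kappa$-tuples from $M$. Move a given $\kappa$-tuple from $N$ into $M$ over $\bigcup X_0$ and a base of $[d/M]$.
\end{proof}

\begin{notation}
Let $\Theta_0$ be the class of $\theta>\chi$ of cofinality $\omega$ that are closed under $\kappa\mapsto\kappa^*$. These are strong limit cardinals. Let $\Theta_{k+1}$ consist of the members of $\Theta_0$ that are limits of members of $\Theta_k$. Each $\Theta_k$ is unbounded and closed under countable suprema, hence so is $\bigcap_k\Theta_k$. A statement holds for \emph{almost all $\theta$} if it holds throughout some $\Theta_k$.

From now on $\theta\in\Theta_0$. \emph{Small} means of size $<\theta$, and $\Sat$ is the class of saturated models of size $\theta$. ``Approximates'' with no bound means ``up to every small cardinal''.
\end{notation}

\begin{defin}
For $M\in\Sat$, write $A\ind_MB$ if every small tuple $a$ from $A$ realizes $[a/M]$ over every small subset of $M\cup B$.
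\end{defin}

\begin{lem}\label{calculus}
Let $M\le N$ be in $\Sat$ and let $a,b$ be small.
\begin{enumerate}
\item $a\ind_Mb$ iff $M$ approximates $b$ over $Ma$ iff $b\ind_Ma$.
\item $a\ind_MN$ iff $[a/N]=[a/M]$. Hence $a\ind_MNB$ iff $a\ind_MN$ and $a\ind_NB$.
\item If $a\ind_Mb$ and $ab\ind_MC$, then $a\ind_MbC$.
\item If $ab\ind_MN$, then $a\ind_Mb$ iff $a\ind_Nb$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $p=[a/M]$, and let $E$ range over small subsets of $M$ on which $p$ is based. If $b'\in M$ and $b'\equiv_Eb$, then by invariance $a$ realizes $p|Eb$ exactly when $b'\equiv_{Ea}b$. This gives the first equivalence in (1). If $a\ind_Mb$, apply Lemma \ref{tools}(3) to a realization of $p$ over a saturated model containing $Mb$. It shows that $M$ approximates $a$ over $Mb$, so $b\ind_Ma$.

Part (2) follows from Lemmas \ref{pattern} and \ref{global}. For (3), move a small $c\in C$ into $M$ over $Eab$ and use invariance. Part (4) follows from (2) and (3).
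\end{proof}

\begin{defin}
A colored order is \emph{standard}, with parameter $\mu\in[\chi^*,\theta)$, if it has the form $Q_\mu[X]$, where $X$ and each of its nonempty final segments have size $\theta$.
\end{defin}

\begin{lem}\label{standard}
Let $I$ be standard with parameter $\mu$.
\begin{enumerate}
\item Let $v\subsetneq n$, and let $d_u\in F(I_u)$ have length at most $\mu$ for $u\subsetneq n$. There are $d'_u\in F(I_{u\cap v})$ with $(d'_u)_u\equiv(d_u)_u$, such that $d'_u=d_u$ for $u\sub v$.
\item For $u\ne\emptyset$, the model $F(I_u)$ is limit over $F(\bigcup_{v\subsetneq u}I_v)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Move each support point of color $w\not\sub v$ to a nearby point of color $w\cap v$, using the saturation of its block.

(2) The points of color $u$ split into $\theta$ cofinal sets. Add these one at a time in order type $\theta\cdot\omega$. By Fact \ref{univ}, it suffices to show that $F(Y\cup Z)$ realizes every $1$-type over $F(Y)$ when $Y,Z\sub I$ are disjoint and $Z$ is cofinal.

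Such a type is realized by a term $t(\bar\imath,\bar\jmath)$ with $\bar\imath\in Y$ and $\bar\jmath$ new points above $Y$. Pick $\bar z\in Z$ above $\bar\imath$, and move the points of $\bar\jmath$ down to the positions of $\bar z$, leftmost first. Each move carries one point $j$ across a convex set $L\sub Y$ containing no argument of $t$. We claim that it does not change the type over $F(Y)$.

Replace $L+\{j\}$ by a long sum of copies $L_\alpha+\{j_\alpha\}$. Let $a_\alpha$ be the value of the term at $j_\alpha$, and let $b_\beta$ enumerate $F((Y\sm L)\cup L_\beta)$. Then $\tp(a_\alpha b_\beta)$ is the type before the move if $\beta\le\alpha$, and the type after it otherwise. By Fact \ref{basic}(4) the two are equal.
\end{proof}

\section{Isolation}

\begin{defin}
A map is \emph{locally elementary} if its restrictions to small sets are elementary. A set $A$ of size $\theta$ is \emph{tame} if for all small $\kappa\ge\chi$ and small $B\sub A$ there is a small $B'\sub A$ with the following property: two $\kappa$-tuples with the same type over every $\kappa'$-tuple from $B'$ have the same type over $B$.
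\end{defin}

By Lemma \ref{pattern}, $Ma$ is tame when $M\in\Sat$ and $a$ is finite.

\begin{lem}\label{criterion}
Let $A\sub T\in\Sat$ with $|A|=\theta$. Assume that for every small $\nu\ge\chi$ there is $A^*\supseteq A$ such that:
\begin{enumerate}
\item $A$ approximates each $\nu$-tuple from $A^*$ over $T$.
\item For some standard $I$ with parameter at least $\nu$, there is a bijection $\dF(I)\to A^*$ that is elementary on sets of size $\nu$.
\end{enumerate}
Then $A$ is tame.
\end{lem}
\begin{proof}
Given $\kappa$ and $B$, let $\nu=|B|+\kappa^*$. There is a $\kappa'$-rich $I_0\sub I$ of size at most $\nu$ such that the image $B^*$ of $\dF(I_0)$ contains $B$. For each $\kappa'$-tuple $b$ from $B^*$, Lemma \ref{witness} gives a set $X_b$ of at most $\kappa^*$ tuples from $A$ that approximates $b$ over $T$ up to $\kappa'$. Let $B'$ be the union of $B$ and all these tuples.

Suppose $c,d$ agree over the $\kappa'$-tuples from $B'$. We may move $cd$ into $T$ over $B'$. Given $b$, pick $x\in X_b$ with $x\equiv_{cd}b$. Then $cb\equiv cx\equiv dx\equiv db$. By Lemma \ref{pattern}, $c\equiv_{B^*}d$.
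\end{proof}

\begin{lem}\label{short}
If $A$ is tame and $c$ is small, every locally elementary map $\sigma$ on $Ac$ is elementary.
\end{lem}
\begin{proof}
We show that for every small $e$ there is $d$ such that $\sigma\cup\{d\mapsto e\}$ is locally elementary. This is enough: repeat $\omega$ times, with $e$ running through a chain of small models whose union $T$ contains $\sigma(Ac)$. The inverse of the resulting map is a $\K$-embedding of $T$ extending $\sigma^{-1}$.

Let $\kappa\ge\chi$ bound the length of $ce$. For small $B\sub A$ choose $d_B$ with $d_BcB\equiv e\,\sigma(cB)$. For $b\in A^{\kappa'}$ let $q(b)=\tp(e\,\sigma(cb))$. By tameness, it suffices to find $d$ with $\tp(dcb)=q(b)$ for all such $b$.

There is a set $E_0\supseteq c$ of size at most $\kappa^*$, not necessarily inside $A$, such that $b\equiv_{E_0}b'$ implies $q(b)=q(b')$. Otherwise, for $\alpha<o(\kappa')$, choose $b_\alpha,b'_\alpha$ with the same type over $c$ and all earlier $d_\beta$, but with $q(b_\alpha)\ne q(b'_\alpha)$. Let $d_\alpha=d_B$, where $B=\bigcup_{\beta\le\alpha}b_\beta b'_\beta$. Then $b_\beta$ and $b'_\beta$ differ over $d_\alpha c$ exactly when $\beta\le\alpha$, which is the order property.

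By a chain of length $(\kappa^*)^+$, build a saturated $N\supseteq E_0$ of size $2^{\kappa^*}$ with the following property: for every $E\sub N$ of size $\kappa^*$, each $b\in A^{\kappa'}$ is conjugate over $E$ to a tuple from $A\cap N$. Let $p=[d_{A\cap N}/N]$, based on $E\sub N$ with $E_0\sub E$ and $|E|\le\kappa^*$. Let $d$ realize $p|NA$. Given $b$, choose $b'\equiv_Eb$ in $A\cap N$. Then $\tp(dcb)=\tp(dcb')=q(b')=q(b)$.
\end{proof}

\begin{defin}
A small $B\sub A$ \emph{isolates} a small tuple $c$ over $A$ if $\tp(c/B)$ has only one extension to each small $B'$ with $B\sub B'\sub A$. A set is \emph{atomic} over $A$ if all its small tuples are isolated over $A$. An \emph{atomic model} over $A$ is a member of $\Sat$ that contains $A$ and is atomic over it. A \emph{primary model} over $A$ is a member of $\Sat$ that contains $A$ and is the union of an $\omega$-chain of small models isolated over $A$.

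Write $A\sqsubseteq C$ if $A\sub C$ and $A$ approximates each small tuple from $C$ over $A$.
\end{defin}

Atomic models are primary. The converse needs an argument, because a small set can be unbounded in an $\omega$-chain.

\begin{lem}\label{isol}\
\begin{enumerate}
\item Let $B$ isolate $c$ over $A$, and let $d\equiv_Bd'$ with $d'$ a small tuple from $A$. Then $\tp(c/B)$ has only one extension to $Bd$, and $d\equiv_{Bc}d'$. So if $A\sqsubseteq C$, then $B$ isolates $c$ over $C$.
\item If $cd$ is isolated over $A$, then so is $c$, and $d$ is isolated over $Ac$. If $C$ is atomic over $A$ and $C'$ is atomic over $AC$, then $CC'$ is atomic over $A$.
\item A primary model $N$ over $A$ is \emph{prime}: every elementary map from $A$ into a $\theta$-saturated model $N'$ extends to a $\K$-embedding $N\to N'$. Two atomic models over $A$ are isomorphic over $A$.
\item Let $A\sub C$ with $A$ tame, and let $c$ be isolated over $C$. If $A$ approximates each small tuple from $C$ over $Ac$, then $c$ is isolated over $A$.
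\end{enumerate}
\end{lem}
\begin{proof}
For (1), conjugate $d$ to $d'$ over $B$. The first assertion of (2) is immediate. For the second, suppose $Bc$ isolates $c'\in C'$ over $AC$, where $B\sub A$ and $c\in C$, and $B_1$ isolates $c$ over $A$. Then $BB_1$ isolates $cc'$ over $A$.

For (3), extend the map to the small models of the chain one at a time. At each step realize the image of the isolating type, which keeps the map locally elementary. The union is a $\K$-embedding. For atomic models, go back and forth.

For (4), let $c$ have length at most $\kappa$ and let $b\in C$ isolate it. By Lemma \ref{witness} there is a small set $X_0$ of tuples from $A$ such that each $d\in A^{\kappa'}$ has some $x\in X_0$ with $x\equiv_{cd}b$. For this $x$, $\tp(c/x)$ determines $\tp(c/d)$. By tameness, $\bigcup X_0$ isolates $c$ over $A$.
\end{proof}

\begin{defin}
A chain of sets is \emph{rigid} if every map on its union that is elementary on each member is elementary. A set $A$ of size $\theta$ is \emph{resolvable} if, for unboundedly many $\theta'<\theta$, there is a cofinal family $\mathcal F\sub[A]^{\theta'}$ in which every chain of length at most $\theta'$ is rigid and has its union in $\mathcal F$.
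\end{defin}

\begin{lem}\label{dense}
Let $A$ be tame and resolvable. Every type of a small tuple over a small $B\sub A$ has a realization isolated over $A$. Moreover, there is a primary model over $A$.
\end{lem}
\begin{proof}
Suppose a type of length at most $\kappa$ has no such realization. Take $\mathcal F$ for some $\theta'\ge|B|+\kappa^*$, and let $\nu$ be least with $2^\nu>2^{\kappa'}$. For $\eta\in{}^{\le\nu}2$ we build $B_\eta\in\mathcal F$ containing $B$, a realization $c_\eta$ of the type, and a model $N_\eta\supseteq B_\eta c_\eta$. We also build coherent $\K$-embeddings $N_\eta\to N_\rho$, for $\eta\sub\rho$, which fix $B_\eta$ and send $c_\eta$ to $c_\rho$.

Since $B_\eta$ does not isolate $c_\eta$, tameness gives two realizations $c_{\eta0},c_{\eta1}$ of $\tp(c_\eta/B_\eta)$ that differ over some $d_\eta\in A^{\kappa'}$. Let $B_{\eta0}=B_{\eta1}$ contain $B_\eta d_\eta$. At a limit, take the union of the sets and the direct limit of the models. By rigidity, the canonical map from the union into the direct limit is elementary, so we may assume it is the inclusion.

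We obtain $2^\nu$ types of length at most $\kappa$ over $\bigcup_\eta d_\eta$, a set of size at most $2^{\kappa'}$. This is too many.

Now write $A=\bigcup_{j<\omega}A_j$ with each $A_j$ small. Suppose the small model $N^j$ is isolated by $B$. Choose a small saturated model containing $N^jA_j$, and replace it by an isolated conjugate over $BA_j$. By Lemma \ref{short} we can move this conjugate over $A$ so that it contains $N^j$ again. Call it $N^{j+1}$. If the sizes tend to $\theta$, the union is in $\Sat$.
\end{proof}

\begin{lem}\label{atomic}
Fix $n\ge1$ and a finite tuple $a$, which is empty unless $n=1$. Assume that for almost all $\theta$:
\begin{enumerate}
\item $\dF(I)a$ is tame and resolvable for each standard $I$.
\item The sets $\dF(I)$ with $I$ standard are all conjugate.
\item If $(Q_\mu[X_i])_{i<\delta}$ is a chain of standard orders with $\delta<\theta^+$, the chain of sets $\dF(Q_\mu[X_i])a$ is rigid.
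\end{enumerate}
Then for almost all $\theta$ there is an atomic model over $A=\dF(I)a$ for each standard $I$.
\end{lem}
\begin{proof}
Let the assumptions hold at $\theta$ and at some $\theta_1>\theta$. Fix $\kappa\in[\chi,\theta)$. We find a member of $\Sat$ containing $A$ whose $\kappa$-tuples are isolated over $A$. This is enough, since a primary model over $A$ embeds into it over $A$, and $\kappa$ is arbitrary.

Let $A^+=\dF(I^+)a$ with $I^+$ standard of size $\theta_1$. If $n=1$, arrange that $F(I)\le F(I^+)$ and $[a/F(I^+)]=[a/F(I)]$. Isolation over $A^+$ is meant relative to $\theta_1$. By (2), for every $\mu\in[\chi^*,\theta_1)$ we can also write $A^+=\dF(J_\mu)a$, where $J_\mu=Q_\mu[\theta_1\cdot\mu^+]$. The colored order $J_\mu$ is $\mu^+$-saturated.

\underline{Claim.} If $R\in\Sat$ is isolated over $A^+$, there is $Z\sub A^+$ of size $\theta$ such that each $\kappa$-tuple $c$ from $R$ is isolated over $A^+$ by a subset of $Z$ of size at most $\kappa^*$.

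\underline{Proof of claim.} Let $B$ isolate $c$, and use the presentation with $\mu=|B|+\kappa^*$. Let $S\sub J_\mu+\lambda$ support $ca$. By saturation of $J_\mu$, a support of $B$ together with $S\cap J_\mu$ decides $(c,a)$. So some order of size at most $\kappa^\flat$ decides it, and that order embeds into $J_\mu$ over $S\cap J_\mu$. By tameness, $c$ is isolated by a set of size at most $\kappa^*$.

Now use the presentation with $\mu=\kappa^*$. Fix a support of $Ra$ of size $\theta$, and let $X$ be the set of blocks that meet it. Enlarge $X$ to $X^+$ by adding the first $\mu^+$ blocks of each convex piece of its complement, or all of them if there are fewer. The blocks are well-ordered, so $|X^+|\le\theta$. As above, each $(c,a)$ is decided by some $Y\sub J_\mu$ of size at most $\mu$. We can move $Y$ into the blocks of $X^+$, preserving order and colors and fixing the blocks of $X$. The image still decides $(c,a)$. So $Z=\dF(Q_\mu[X^+])a$ works. $\dagger_{\text{Claim}}$

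Write $I^+=Q_{\mu_0}[X_*]$. For $\alpha\le\kappa^+$ we build an increasing continuous chain of sets $A_\alpha=\dF(Q_{\mu_0}[X_\alpha])a\sub A^+$, given by standard orders of size $\theta$. If $n=1$ we start with $A_0\supseteq A$. We also build $R_\alpha\in\Sat$ containing $A_\alpha$, and coherent $\K$-embeddings $R_\alpha\to R_\beta$ over $A_\alpha$.

At a successor, use Lemma \ref{dense} to move $R_\alpha$ over $A_\alpha$ to a model $R$ isolated over $A^+$. Let $A_{\alpha+1}$ contain the set $Z$ of the claim, and let $R_{\alpha+1}\supseteq RA_{\alpha+1}$. At limits take direct limits and use (3).

Every $\kappa$-tuple of $R_{\kappa^+}$ is conjugate, over some $A_{\alpha+1}$, to a tuple of the corresponding $R$. So it is isolated over $A_{\kappa^+}$. Finally $A_{\kappa^+}$ is conjugate to $A$, by (2) or, if $n=1$, by Lemma \ref{tools}(2).
\end{proof}

\begin{cor}\label{domination}
For almost all $\theta$, if $M\in\Sat$ and $a$ is finite, there is an atomic model $M[a]$ over $Ma$. It is \emph{dominated} by $a$: if $a\ind_MB$, then $M[a]\ind_MB$.
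\end{cor}
\begin{proof}
Let $(M_i)$ be a chain of saturated models of one size $\lambda>\chi^*$, of length $<\lambda^+$. If $a\equiv_{M_i}a'$ for all $i$, then $a\equiv_{\bigcup M_i}a'$ by local character. So the chain $(M_ia)$ is rigid, and Lemma \ref{atomic} applies with $n=1$. Domination follows from Lemmas \ref{calculus}(1) and \ref{isol}(1).
\end{proof}

We write $M[a]$ for any such model. It can be chosen inside any $\theta$-saturated model containing $Ma$.

\section{Regular types and finite character}

\begin{hypothesis}
The conclusion of Corollary \ref{domination} holds at $\theta$. Models are in $\Sat$ unless we say otherwise.
\end{hypothesis}

\begin{lem}\label{pairs}
Let $M\le M_1,M_2$ with $M_1\ind_MM_2$. If $\K$-embeddings $f_\ell:M_\ell\to\C$ agree on $M$ and $f_1M_1\ind_{f_1M}f_2M_2$, then $f_1\cup f_2$ is elementary.
\end{lem}
\begin{proof}
The map is locally elementary by the definition of $\ind$. By Lemma \ref{short} it suffices to show that $M_1\cup M_2$ is tame. We use Lemma \ref{criterion}. Fix $T\supseteq M_1M_2$, a small $\nu$, and a standard $2$-colored $I$ with parameter $\nu^*$.

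Call two extensions of a model $L$ \emph{$\nu$-free} if each $\nu$-tuple from either one is independent from the other over $L$. By Lemmas \ref{standard} and \ref{global}, $F(I_{\{0\}})$ and $F(I_{\{1\}})$ are $\nu$-free and limit over $F(I_\emptyset)$. By universality, any two extensions of a model can be made $\nu$-free by moving one of them over the base.

Choose $N_1$ limit over $M_1$ and $\nu$-free from $T$ over $M_1$. Choose $T'\supseteq TN_1$, and $N_2$ limit over $M_2$ and $\nu$-free from $T'$ over $M_2$. Let $A^*=N_1\cup N_2$. Condition (1) holds: move the part in $N_2$ into $M_2$, and then the part in $N_1$ into $M_1$.

A $\nu$-tuple $b\in N_2$ is approximated over $N_1$ by tuples $b'\in M_2$, and each has $b'\ind_MN_1$ by transitivity. So $b\ind_MN_1$. Extend an isomorphism $F(I_\emptyset)\to M$ to isomorphisms $F(I_{\{0\}})\to N_1$ and $F(I_{\{1\}})\to N_2$. Their union is elementary on sets of size $\nu$, which is condition (2).
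\end{proof}

In the rest of the paper, $p,q,r$ denote global types $[a/M]$ with $a$ finite. Each is based on a set of size at most $\chi^*$.

\begin{defin}
Write $p\perp q$ if $a\ind_Mb$ for all realizations $a$ of $p|M$ and $b$ of $q|M$, where both types are based in $M$. By conjugation, the choice of $M$ does not matter. Write $p\perp M$ if $p\perp q$ for every $q$ based in $M$.

A set $J$ of elements outside $M$ is \emph{independent over $M$} if $J_0\ind_MJ_1$ for all disjoint finite $J_0,J_1\sub J$.
\end{defin}

By Lemma \ref{calculus}(1),(3), a sequence is independent as soon as each element is independent from each finite set of its predecessors.

\begin{lem}\label{weight}
Let $M\in\Sat$.
\begin{enumerate}
\item Realizations over $M$ of pairwise orthogonal nonalgebraic $1$-types based in $M$ are independent over $M$.
\item If $J$ is independent over $M$ and $b$ is finite, then $b\ind_Ma$ for all but finitely many $a\in J$.
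\end{enumerate}
\end{lem}
\begin{proof}
(1) Given $a_0,\dots,a_m$, domination gives $a_i\ind_MM[a_0]$ for $i>0$. Apply induction over $M[a_0]$, and transitivity.

(2) Let $a_0,a_1,\dots\in J$ be distinct. Put $M_0=M$ and $M_{i+1}=M_i[a_i]$. By domination and Lemma \ref{calculus}(4), each finite subset of $\{a_j:j\ge i\}$ is independent from $M_i$ over $M$. By local character, $b\ind_{M_i}\bigcup_jM_j$ for some $i$. Then $a_i\ind_Mb$.
\end{proof}

For $1$-types, put $q<p$ if $q\ne p$ and $q|E=p|E$ for some saturated $E$ of size $(\chi^*)^+$ in which $p$ is based. This relation is well-founded. Indeed, by conjugation an infinite descending sequence can be replaced by one whose witnesses $E_i$ increase. The types $p_i|E_i$ then have a common realization, by a direct limit, and local character gives $p_i=p_{i+1}$ for some $i$. Let $\rk$ be the rank function of $<$. It is invariant under automorphisms.

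\begin{defin}
A nonalgebraic $1$-type is \emph{regular} if it is orthogonal to all $1$-types of smaller rank.
\end{defin}

\begin{lem}\label{regular}\
\begin{enumerate}
\item Let $N$ be $\theta$-saturated of any size, and let $(M_s)$ be a directed family of submodels in $\Sat$ whose union is not $N$. There are $s$ and an element $a\in N$ such that $[a/M_s]$ is regular and $a\ind_{M_s}M_t$ for all $t$.
\item If $p\not\perp q$ are regular and based in $M$, and $b$ realizes $q|M$, then $M[b]$ realizes $p|M$. Hence $p$ and $q$ are orthogonal to the same types, and $\not\perp$ is an equivalence relation on regular types.
\item If $p\perp M$, $M\le M'$, and $p$ is based on a small $E$ with $E\ind_MM'$, then $p\perp M'$.
\item If $p$ is regular and $p\not\perp M$, then $p\not\perp q$ for some regular $q$ based in $M$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Choose $a$ outside the union, and $s$, so that $p=[a/M_s]$ has least rank. Then $a$ realizes $p$ over every $M_t$. Suppose $\rk(q)<\rk(p)$ and $q\not\perp p$. Conjugating over a base of $p$, we may assume that $q$ is based in $M_s$. There are a realization $b$ of $q|M_s$ and a small saturated $E\le M_s$ of size $>\chi^*$, containing bases of $p$ and $q$ of size at most $\chi^*$, such that $a$ does not realize $p|Eb$. Choose $b'\in N$ with $b'\equiv_{Ea}b$. Then $b'$ lies in no $M_t$, and $\rk[b'/M_s]\le\rk(q)$. This contradicts minimality.

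(2) The two ranks are equal. Take $a$ realizing $p|M$, and $E\le M$ as in (1), such that $b$ does not realize $q|Ea$. Choose $a'\in M[b]$ with $a'\equiv_{Eb}a$. Then $[a'/M]\not\perp q$, so its rank is at least $\rk(p)$. As it extends $p|E$, it equals $p$. The last sentence follows by domination.

(3) A base of a type based in $M'$ can be moved into $M$ over $E$.

(4) Let $p$ be based on a small $E$, and let $r\not\perp p$ be based on a small $E'\sub M$. Choose $E_i\sub M$, for $i<\omega$, with the same type as $E$ over $E'E_0\dots E_{i-1}$. Let $p_i$ be the corresponding conjugate of $p$. Each $p_i\not\perp r$, and $(p_i,p_j)$ is conjugate to $(p_i,p)$ for $i<j$. If $p_i\perp p$ for all $i$, the $p_i$ are pairwise orthogonal. A realization of $r|M$ then depends on infinitely many members of an independent set, contradicting Lemma \ref{weight}.
\end{proof}

\begin{defin}
Let $M\le N_0$. An \emph{$M$-tower} from $N_0$ to $N_\delta$ is a continuous chain $(N_\alpha)_{\alpha\le\delta}$, with $\delta<\theta^+$ and $N_{\alpha+1}=N_\alpha[c_\alpha]$, such that each $[c_\alpha/N_\alpha]$ is regular and is either based in $M$ or orthogonal to $M$. Its \emph{basis} is the set of $c_\alpha$ of the first kind.

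A set $J\sub N$ \emph{controls} $N$ over $M$ if it is independent over $M$, its members have regular types over $M$, and every finite $b$ that is independent over $M$ from each finite subset of $J$ satisfies $b\ind_MN$.
\end{defin}

\begin{lem}\label{towers}
Let $M\le N_0\le N$.
\begin{enumerate}
\item The basis of an $M$-tower from $M$ to $N$ controls $N$ over $M$.
\item There is an $M$-tower from $N_0$ to $N$. If $J$ controls $N$ over $M$, there is one from $M$ to $N$ with basis $J$.
\item (Lifting) Let $(N_\alpha,c_\alpha)$ be a tower from $N_0$ to $N$, and let $f:N_0\to T$ be a $\K$-embedding. There are a continuous chain $(T_\alpha)_{\alpha\le\delta}$ with $T_0=T$ and an extension $f:N\to T_\delta$ such that $T_{\alpha+1}=T_\alpha[fc_\alpha]$ and $[fc_\alpha/T_\alpha]=[fc_\alpha/fN_\alpha]$. Every finite $b\in T$ then satisfies $b\ind_{fN_0}fN$.
\end{enumerate}
\end{lem}
\begin{proof}
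(1) The basis $J$ is independent. Let $b$ be independent over $M$ from its finite subsets. We show by induction that $bJ_0\ind_MN_\alpha$ for all finite $J_0\sub J\sm N_\alpha$. Limits follow from local character. For $J_0\sub J\sm N_{\alpha+1}$ we have $c_\alpha\ind_{N_\alpha}bJ_0$. This holds by Lemma \ref{calculus}(3),(4) if $c_\alpha\in J$, and by orthogonality otherwise. Now use domination and transitivity.

(2) If $N_\alpha\ne N$, Lemma \ref{regular}(1) gives $c\in N$ with $[c/N_\alpha]$ regular. If this type is not orthogonal to $M$, parts (4) and (2) of that lemma give an element of $N_\alpha[c]\le N$ whose type is regular and based in $M$. So the tower can be continued until it reaches $N$.

Given $J$, use its elements first. The induction in (1), with $b$ empty, shows that their types remain based in $M$. No later $c_\alpha$ has a type based in $M$, since control would give $c_\alpha\ind_MN$.

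(3) Let $fc_\alpha$ realize the image of $[c_\alpha/N_\alpha]$ over $T_\alpha$, and extend $f$ by primality. Domination gives $b\ind_{fN_\alpha}fN_{\alpha+1}$. Conclude by transitivity and local character.
\end{proof}

\begin{thm}\label{control}
Let $M\le N$ and $M\le M'$, and let $J$ control $N$ over $M$. If $J_0\ind_MM'$ for all finite $J_0\sub J$, then $N\ind_MM'$.
\end{thm}
\begin{proof}
Fix a small $c\in N$. Write $N$ as the union of an $\omega$-chain of small models $N^j\supseteq c$, and realize the types $[N^j/M]|M'$ successively. This gives $f:N\to\C$ over $M$ such that $f(c)$ and all finite tuples of $fN$ are independent from $M'$ over $M$. It suffices to show that $f\cup\id_{M'}$ is elementary.

Let $(M_\beta,b_\beta)$ be a tower from $M$ to $M'$. We build continuous chains of models $T_\beta\supseteq NM_\beta$ and of $\K$-embeddings $f_\beta:T_\beta\to\C$ extending $f\cup\id_{M_\beta}$, such that $J$ controls $T_\beta$ over $M_\beta$. Start with $T_0=N$.

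At a limit $\delta$, we must check control. Let a finite $b$ be independent over $M_\delta$ from the finite subsets of $J$. Choose $\beta<\delta$ with $b\ind_{M_\beta}M_\delta$ and $b\ind_{T_\beta}T_\delta$. Control at $\beta$ gives $b\ind_{M_\beta}T_\beta$. Hence $b\ind_{M_\delta}T_\delta$.

At a successor, take an $M_\beta$-tower from $M_\beta$ to $T_\beta$ with basis $J$. Lift it along the inclusion $M_\beta\le M_{\beta+1}$, obtaining $g:T_\beta\to T^+$. Over $M_\beta$, the element $b_\beta$ is independent from $gT_\beta$ by Lemma \ref{towers}(3), and from $T_\beta$ and $f_\beta T_\beta$ by control. By domination, $M_{\beta+1}$ is independent from each of these three models over $M_\beta$.

By Lemma \ref{regular}(3), the lifted chain is an $M_{\beta+1}$-tower with basis $gJ$. So $gJ$ controls $T^+$ over $M_{\beta+1}$. By Lemma \ref{pairs} we may assume that $g$ is the inclusion. By the same lemma, $f_\beta\cup\id_{M_{\beta+1}}$ extends to $T_{\beta+1}:=T^+$.
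\end{proof}

\begin{cor}\label{finite}
Let $M\le N$ and $M\le M'$.
\begin{enumerate}
\item A finite tuple is independent from $N$ over $M$ if it is independent from each finite tuple of $N$.
\item (Finite character) If $a\ind_MM'$ for all finite $a\in N$, then $N\ind_MM'$.
\item (Extension) For any set $B$ there is a copy $N'$ of $N$ over $M$ with $N'\ind_MB$.
\end{enumerate}
\end{cor}
\begin{proof}
Some set controls $N$ over $M$, which gives (1) and (2). For (3), construct $f$ as at the start of the previous proof, over a large saturated model containing $MB$, and apply (2).
\end{proof}

\section{Systems of every dimension}\label{sec-systems}

We continue to assume that models are in $\Sat$. Let $P$ be a meet-semilattice in which each element has finitely many predecessors, and let $Q\sub P$ be finite, nonempty and downward closed.

\begin{defin}
A \emph{system} on $Q$ is a family $(M_s)_{s\in Q}$ with $M_s\le M_t$ for $s\le t$. It is \emph{independent} if for each $v\in P$ and all small $d_s\in M_s$ there are $d'_s\in M_{s\wedge v}$ with $(d'_s)_s\equiv(d_s)_s$, such that $d'_s=d_s$ for $s\le v$. We call this a \emph{projection to $v$}. Put $D_t=\bigcup_{s<t}M_s$.

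An \emph{$n$-boundary} is a system on the proper subsets of $n$, with $P=\mathcal P(n)$. For a tuple $d=(d_u)$ with $d_u\in M_u$, the \emph{$v$-candidates} are the tuples $(d'_u)$ with $d'_u\in M_{u\cap v}$. The boundary is \emph{weakly independent} if, for each $v\subsetneq n$ and each finite $d$, the $v$-candidates approximate $d$ over $M_v$ up to $\chi^*$. It is \emph{generic} if each $M_u$ with $u\ne\emptyset$ is limit over a model containing $D_u$.
\end{defin}

Weak independence implies $M_u\cap M_v=M_{u\cap v}$. So a coherent family of isomorphisms between the models of two weakly independent boundaries induces a bijection of their unions. We call it an \emph{isomorphism}. By Lemma \ref{standard}, $(F(I_u))_u$ is weakly independent and generic for standard $I$.

Suppose a system is independent and $t$ has lower covers $t_0,\dots,t_{n-1}\in Q$. The models indexed by $\bigwedge_{j\notin u}t_j$, for $u\subsetneq n$, then form an independent $n$-boundary with union $D_t$.

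\begin{lem}\label{add}
Let $(M_s)_{s\in Q}$ be independent with union $C$, and let $t$ be minimal in $P\sm Q$. Let $R$ be an atomic model over $D_t$, and let $M_t\ge R$ satisfy $M_t\ind_RC$. Then the system on $Q\cup\{t\}$ is independent. In particular one may take $M_t=R$.
\end{lem}
\begin{proof}
Projection to $t$ gives $D_t\sqsubseteq C$. So tuples from $R$ are isolated over $C$ by subsets of $D_t$. Fix $v\in P$, a small $a\in M_t$, and a small $d=(d_s)_{s\in Q}$.

Suppose $t\le v$. Let $[a/R]$ be based on a small $E\sub R$, isolated by $B\sub D_t$. A projection $\pi$ of $dB$ to $v$ fixes $B$. Hence $\pi d\equiv_Ed$, and so $\pi d\equiv_ad$ by invariance.

Suppose $t\not\le v$, so that $t\wedge v\in Q$. Choose $a'\in R$ with $a'\equiv_da$, isolated by $B\sub D_t$. Let $\pi$ be a projection of $dB$ to $v$. As $\pi B\sub M_{t\wedge v}$, there is $a''\in M_{t\wedge v}$ with $a''\pi(B)\equiv a'B$. By isolation, $a''\pi(d)\equiv a'd\equiv ad$.
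\end{proof}

\begin{thm}\label{systems}
For each $n\ge1$, the following hold for almost all $\theta$.
\begin{itemize}
\item[$(A_n)$] The union of an independent $n$-boundary is tame. Isomorphisms between independent $n$-boundaries are elementary.
\item[$(B_n)$] Weakly independent $n$-boundaries are independent.
\item[$(C_n)$] There is an atomic model over the union of each independent $n$-boundary.
\end{itemize}
\end{thm}

The case $n=1$ is clear. The rest of the section proves the induction step.

\begin{hypothesis}
$n\ge2$, and the theorem holds below $n$. Each lemma is asserted for almost all $\theta$.
\end{hypothesis}

Given an $n$-boundary and $k<n$, we write
\[
\hat k=n\sm\{k\},\qquad M=M_{\hat k},\qquad D=D_{\hat k},\qquad H=\bigcup_{k\in u\subsetneq n}M_u.
\]
The union of the boundary is $H\cup M$. The sets $D\sub H$ are unions of $(n-1)$-boundaries.

\begin{lem}\label{local}
Let $\sigma$ be an isomorphism from an independent $n$-boundary onto a weakly independent one, and let $\nu\ge\chi$ be small. Assume that $\sigma D$ approximates each $\nu$-tuple from $\sigma H$ over $\sigma M$ up to $\nu^*$. Then $\sigma$ is elementary on sets of size $\nu$.
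\end{lem}
\begin{proof}
By $(A_{n-1})$ and $(B_{n-1})$, $\sigma$ is elementary on $H$. By $(C_{n-1})$ there is an atomic model $R\le M$ over $D$. Let $d\in H$ and $e\in M$ have length $\nu$. By Lemma \ref{witness} there is a small $E\sub D$ such that, up to $\nu$, $E$ approximates $d$ over $M$ and $\sigma E$ approximates $\sigma d$ over $\sigma M$.

Choose $e'\in R$ with $e'\equiv_Ee$. Approximating over $ee'$ and over $\sigma(ee')$ gives $de\equiv de'$ and $\sigma(de)\equiv\sigma(de')$. Since $D\sqsubseteq H$, some $B\sub D$ isolates $e'$ over $H$. As $\sigma$ is elementary on $Bd$ and on $Be'$, we get $de'\equiv\sigma(de')$.
\end{proof}

\begin{lem}\label{enlarge}
Let $(M_u)$ be an independent $n$-boundary contained in $T\in\Sat$, and let $k<n$. There is an independent $n$-boundary $(M'_u)$, its \emph{$k$-enlargement}, such that:
\begin{enumerate}
\item $M'_u=M_u$ if $k\notin u$.
\item If $k\in u$, then $M'_u$ is limit over a model containing $M_u$ and all $M'_v$ with $v\subsetneq u$.
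\item Each small tuple $(d_u)$ with $d_u\in M'_u$ is approximated over $T$ by the tuples $(d'_u)$ with $d'_u\in M_u$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $M_n=T$. The system on $\mathcal P(n)$ is independent, because a projection to $v\subsetneq n$ extends to tuples from $T$ by saturation of $M_v$. Let $P=\mathcal P(\hat k)\times\{0,1,2\}$, and place $M_w$ at $(w,0)$ and $M_{w\cup\{k\}}$ at $(w,1)$.

Add the vertices $(w,2)$, for $w\subsetneq\hat k$, in increasing order. Each has $|w|+1<n$ lower covers, so there is an atomic model $R$ over its predecessors. By extension, choose $M'_{w\cup\{k\}}$ limit over $R$ and independent over $R$ from the system built so far. The result is independent by Lemma \ref{add}. Projection to $(\hat k,1)$ gives (3).
\end{proof}

Enlarging in the directions $0,\dots,n-1$ in turn, with increasing models $T$, produces a generic independent boundary.

\begin{lem}\label{An}
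For standard $I$, every generic independent $n$-boundary is isomorphic to $(F(I_u))_u$. Moreover $(A_n)$ holds.
\end{lem}
\begin{proof}
Define isomorphisms $M_u\to F(I_u)$ by induction on $u$. For $u\ne\emptyset$, the map already defined on $D_u$ is elementary by $(A_{|u|})$ and $(B_{|u|})$. So we need only see that a limit model over $L_1\supseteq D_u$ and a limit model over $L_2\supseteq D_u$ are isomorphic over $D_u$. Both are isomorphic over $D_u$ to a limit model over a model containing $L_1L_2$.

Let $A\sub T$ be the union of an independent boundary, and let $A^*$ be the union of its generic enlargement. Condition (1) of Lemma \ref{criterion} holds by Lemma \ref{enlarge}(3). Condition (2) holds by Lemmas \ref{standard}(1) and \ref{local}, using a standard order with parameter $\nu^*$. So $A$ is tame. An isomorphism of independent boundaries is locally elementary by Lemma \ref{local}, hence elementary by Lemma \ref{short}.
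\end{proof}

\begin{lem}\label{Bn}
Let $(M_u)$ be an $n$-boundary and let $k<n$. Assume that the smaller boundaries $(M_u)_{k\in u\subsetneq n}$ and $(M_v)_{v\subsetneq u}$, for $\emptyset\ne u\subsetneq n$, are independent. Assume also that the $\hat k$-candidates approximate each finite tuple from $H$ over $M$ up to $\chi^*$. Then they approximate each small tuple from $H$ over $M$. In particular $(B_n)$ holds.
\end{lem}
\begin{proof}
Let $R\le M$ be an atomic model over $D$. We build an $R$-tower from $R$ to a model $T$, together with coherent $\K$-embeddings $f$ of the models $M_u$, $k\in u\subsetneq n$, into $T$ over $D$. We require that the basis of the tower lies in $fH$, and that the models $fM_u$, with $R$ at the vertex $\hat k$, form an independent system.

Start with $T=R$ and the models $M_v$ for $v\subsetneq\hat k$. Treat the sets $u\ni k$ in increasing order. Let $R_u\le M_u$ be an atomic model over $D_u$. The map $f$ is elementary on $D_u$ by $(A_{|u|})$, so it extends to $R_u\to T$. Take an $M_{u\sm\{k\}}$-tower from $R_u$ to $M_u$ and lift it over $T$.

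By Lemma \ref{towers}(3) and finite character, $fM_u\ind_{fR_u}T$. So the system stays independent by Lemma \ref{add}. In particular $fM_u\ind_{M_{u\sm\{k\}}}R$. By Lemma \ref{regular}(3), each type in the lifted chain is therefore based in $R$ or orthogonal to $R$. Append this chain to the tower, and replace $T$ by its last model.

At the end, $f$ is elementary on $H$ by $(A_{n-1})$. Since $D\sqsubseteq fH$ and $R$ is atomic over $D$, the map $f^{-1}\cup\id_R$ is locally elementary. Its domain is tame by $(A_n)$, so it is elementary. We may thus assume that $f$ is the identity.

Each finite $d\in H$ satisfies $d\ind_RM$, by the assumption and Lemma \ref{global}. The basis of the tower lies in $H$, so $T\ind_RM$ by Theorem \ref{control}. The candidates approximate each small $d\in H$ over $R$, because the system we built is independent. By Lemma \ref{tools}(3) they approximate it over $M$.

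For $(B_n)$, the smaller boundaries of a weakly independent boundary are independent by induction. So we have projections to every $\hat k$, and the other projections are compositions of these.
\end{proof}

\begin{lem}\label{resolve}
An increasing chain of at most $\theta$ independent $n$-boundaries has an independent union, and the chain of their underlying sets is rigid. The union $A$ of an independent $n$-boundary $(M_u)$ is resolvable.
\end{lem}
\begin{proof}
By local character and Lemma \ref{tools}(3), the union of the chain is weakly independent, hence independent. Suppose a map is elementary on each member. Its image is again the union of such a chain, and the map is an isomorphism of boundaries. So it is elementary by $(A_n)$.

Let $\theta'<\theta$ be a cardinal at which this and $(B_n)$ hold. Let $\mathcal F$ consist of the $B\sub A$ such that $(B\cap M_u)_u$ is an independent boundary of saturated models of size $\theta'$. It remains to see that $\mathcal F$ is cofinal.

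Cover a given set of size $\theta'$ by an $\omega$-chain of sets $B^j$ of size $2^{\nu_j}<\theta'$, where $\nu_j\ge\chi^{**}$. By closing off $\nu_j^+$ times, arrange that each $B^j\cap M_u$ is saturated of size $2^{\nu_j}$. Arrange also that the $v$-candidates in $B^j$ approximate each finite tuple from $B^j$ over $B^j\cap M_v$ up to $\chi^{**}$. As in the first paragraph, $\bigcup_jB^j$ is weakly independent, so it belongs to $\mathcal F$.
\end{proof}

\begin{lem}
$(C_n)$ holds.
\end{lem}
\begin{proof}
Lemmas \ref{An}--\ref{resolve} verify the assumptions of Lemma \ref{atomic}. So there is an atomic model over each generic independent $n$-boundary. It remains to descend along one enlargement. Let $(M'_u)$, with union $A'$, be a $k$-enlargement of $(M_u)$, with union $A$. Let $R'$ be an atomic model over $A'$. By Lemma \ref{dense} there is a primary model $R=\bigcup_jR^j\le R'$ over $A$. We show that $R$ is atomic over $A$.

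Consider the $n$-boundary with $M_{w\cup\{k\}}$ at $w$ and $M'_{w\cup\{k\}}$ at $w\cup\{k\}$, for $w\subsetneq\hat k$, and with $R$ at $\hat k$. The smaller boundaries named in Lemma \ref{Bn} are independent, as parts of the system built in Lemma \ref{enlarge}. We check the other assumption. Let $d$ be a finite tuple from the models $M'_{w\cup\{k\}}$, and let $X$ be its set of candidates.

The set $X$ approximates $d$ over $A$. By Lemma \ref{isol}(1), Lemma \ref{witness} applies to the family of those $\chi^*$-tuples from $R$ that are isolated over $A$. Let $X_0\sub X$ be the resulting set. By local character, $[d/R]$ is based on a subset of some $R^j$.

Given any $\chi^*$-tuple $e\in R$, let $B$ contain $\bigcup X_0$ and isolate $R^j$. By Lemma \ref{dense}, $R^je$ has an isolated conjugate over $B$. Its first part has the type of $R^j$ over every small subset of $A$. So by saturation there is an isolated $e'\in R$ with $e'\equiv_{BR^j}e$. Pick $x\in X_0$ with $x\equiv_{e'}d$. Then $xe\equiv xe'\equiv de'\equiv de$.

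So Lemma \ref{Bn} applies. Since $M'_{\hat k}=M_{\hat k}\sub R$, it follows that $A$ approximates each small tuple from $A'$ over $R$. By Lemma \ref{isol}(4), $R$ is atomic over $A$.
\end{proof}

This completes the proof of Theorem \ref{systems}.

\part{The main gap}

\section{Constructions and dimension}

\begin{hypothesis}
In Part 2, $\theta$ is a fixed member of $\bigcap_k\Theta_k$. Thus all results of Part 1 hold at $\theta$.
\end{hypothesis}

Let $W$ be a partial order in which each set $\langle w\rangle=\{v:v\le w\}$ is finite. The letters $s,t$ range over finite downward closed subsets of $W$, and $V$ ranges over arbitrary ones.

\begin{defin}
A \emph{construction} on $W$ is a family $(N_s)$ in $\Sat$ such that:
\begin{enumerate}
\item Each finite downward closed subfamily is an independent system.
\item $N_s$ is atomic over $\bigcup_{t\subsetneq s}N_t$ whenever $s$ has at least two maximal elements.
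\end{enumerate}
We put $M_w=N_{\langle w\rangle}$, $M_w^-=N_{\langle w\rangle\sm\{w\}}$, and $N(V)=\bigcup_{s\sub V}N_s$.
\end{defin}

Each $N(V)$ is $\theta$-saturated, and it lies in $\Sat$ if $|V|\le\theta$.

\begin{remark}\label{build}
Constructions can be built one element at a time, with unions at limits. Add to $W$ a maximal element $w$ whose set of predecessors is $s_0$. Choose any $M_w\ge N_{s_0}$ independent over $N_{s_0}$ from every $N_s$. By extension, any isomorphism type over $N_{s_0}$ is available. By $(C_n)$ and Lemma \ref{add}, the remaining models can be chosen by induction on $|s|$. This can be done inside any $\theta$-saturated model containing $N(W)\cup M_w$.
\end{remark}

A regular type $q$ is \emph{orthogonal to the step $w$} if $q\perp[c/M_w^-]$ for all finite $c\in M_w$. This holds if $q\perp M_w^-$. By extension and domination, it also holds if $M_w=M_w^-[a]$ and $q\perp[a/M_w^-]$.

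\begin{lem}\label{constr}
In any construction:
\begin{enumerate}
\item If $|V|,|V'|\le\theta$, then $N(V)\ind_{N(V\cap V')}N(V')$. Each $1$-type based in $N(V)$ is based in some $N_s$ with $s\sub V$.
\item If $w$ is maximal in $s$, then $N_s$ is atomic over $N_{s\sm\{w\}}\cup M_w$.
\item Let $s_0\sub V\sub V'$. Let $q$ be regular, based in $N_{s_0}$, and orthogonal to all steps in $V'\sm V$. If $a$ realizes $q|N_s$ for all $s\sub V$, it does so for all $s\sub V'$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) We have $N_s\ind_{N_{s\cap t}}N_t$. By Corollary \ref{finite}(1), each finite tuple from $N_s$ is independent from $N(V')$ over $N_{s\cap V'}$. Now use finite character. For the second assertion, let $a$ realize the type over $N(V)$, choose $s\sub V$ with $\rk[a/N_s]$ least, and use Corollary \ref{finite}(1).

(2) List the sets $t\sub s$ containing $w$ by size. The first is $\langle w\rangle$. For each later $t$, projection to $t$ and Lemma \ref{isol}(1) show that $N_t$ is atomic over the union of $N_{s\sm\{w\}}$ and the earlier models. Apply Lemma \ref{isol}(2).

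(3) Let $s\supseteq s_0$. Passing from $s\cap V$ to $s$ one element at a time, we may assume that $w\notin V$ is maximal in $s$ and that $a$ realizes $q$ over $N=N_{s\sm\{w\}}$. For finite $c\in M_w$, orthogonality gives $c\ind_Na$, so $c\ind_{M_w^-}N[a]$. By finite character, $M_w\ind_{M_w^-}N[a]$. Hence $N$ approximates $a$ over $NM_w$. By (2) and Lemma \ref{isol}(1), it approximates $a$ over $N_s$.
\end{proof}

\begin{defin}
Let $q$ be regular and let $N$ be $\theta$-saturated. Consider the sets $J\sub N$ that are independent over some $M\le N$ in $\Sat$, with $[a/M]$ regular and nonorthogonal to $q$ for all $a\in J$. Let $\dim(q,N)$ be the supremum of $\theta$ and the sizes of these sets.
\end{defin}

Dimension depends only on the nonorthogonality class of $q$, and automorphisms of $\C$ preserve it.

\begin{lem}\label{dim}
If $q$ is orthogonal to all but $\nu\ge\theta$ steps, then $\dim(q,N(W))\le\nu$. Equality holds if there are $\nu$ steps with the same predecessors, each of the form $M_w=M_w^-[a_w]$ with $[a_w/M_w^-]=q$.
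\end{lem}
\begin{proof}
Suppose $J$ and $M$ are as in the definition and $|J|>\nu$. Choose $V_1$ of size at most $\theta$ with $M\le N(V_1)$. Choose $V\supseteq V_1$ of size at most $\nu$ containing the exceptional steps. For each $s\sub V$, all but $\theta$ members of $J$ are independent from $N(V_1\cup s)$ over $M$, by Lemma \ref{weight}(2) and Corollary \ref{finite}(1). So one $a\in J$ has this property for all $s\sub V$.

By Lemma \ref{constr}(1),(3), $a$ realizes the nonalgebraic type $[a/M]$ over every $N_s$. But $a$ belongs to some $N_s$, a contradiction. For equality, the $a_w$ are independent by Lemma \ref{constr}(1).
\end{proof}

\section{Structure}

\begin{defin}
$\Ks$ has the \emph{dimensional order property} (DOP) if there are $M_0\le M_1,M_2$ in $\Sat$ with $M_1\ind_{M_0}M_2$, an atomic model $M_3$ over $M_1\cup M_2$, and a regular $p$ based in $M_3$ with $p\perp M_1$ and $p\perp M_2$. Otherwise it has \emph{NDOP}.

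It is \emph{deep} if there is a chain $(M_n)_{n<\omega}$ in $\Sat$ with $M_{n+1}=M_n[a_n]$, where each $[a_n/M_n]$ is regular and $[a_{n+1}/M_{n+1}]\perp M_n$. Otherwise it is \emph{shallow}.
\end{defin}

For a tree of height at most $\omega$, we let $W$ be the tree without its root and attach $N_\emptyset$ to the root. Thus every node $w$ carries a model $M_w$. We write $w^-$ for the parent of $w$.

\begin{defin}
A \emph{decomposition} of $N$ is a construction on a tree such that $N(W)=N$ and, for each $w\in W$:
\begin{enumerate}
\item $M_w=M_{w^-}[a_w]$, with $[a_w/M_{w^-}]$ regular.
\item If $w^-$ is not the root, then $[a_w/M_{w^-}]\perp M_{w^{--}}$.
\end{enumerate}
\end{defin}

\begin{thm}\label{structure}
Assume NDOP. Every $\theta$-saturated $N$ has a decomposition. Among $\theta$-saturated models, $N$ is prime and minimal over the union of the models $M_w$. Any isomorphism between two such trees of models extends to the models they decompose.
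\end{thm}
\begin{proof}
In a construction on a tree, each regular type based in $N_s$ is nonorthogonal to some $M_v$, where $v\in s$ or $v$ is the root. This follows by induction on $|s|$ from NDOP and Lemmas \ref{constr}(2) and \ref{regular}(2),(4).

Build a decomposition inside $N$ as in Remark \ref{build}, starting with any $N_\emptyset$. Suppose $N(W)\ne N$. Lemma \ref{regular}(1) gives $s$ and $a\in N$ such that $p=[a/N_s]$ is regular and $a\ind_{N_s}N_t$ for all $t$. Choose $v$ as above, minimal with $p\not\perp M_v$. Choose a regular $q\not\perp p$ based in $M_v$. If $v$ is not the root, then $q\perp M_{v^-}$.

By Lemma \ref{regular}(2), some $b\in N_s[a]\le N$ realizes $q|N_s$. By domination, $b$ realizes $q$ over every $N_t$. So we can give $v$ a new child carrying $M_v[b]\le N$. The process must stop, and then $N(W)=N$.

For primality, start with the identity on the tree and embed the remaining $N_s$ by induction on $|s|$. Keep the map locally elementary on each finite union of models on which it is defined. On $D_s$ it is then elementary by Lemma \ref{short}, so it extends to $N_s$. Projection to $s$ and Lemma \ref{isol}(1) show that local elementarity is preserved.

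For minimality, suppose a proper $\theta$-saturated submodel of $N$ contains the tree. By primality it contains a construction with the same tree of models. The step above gives a node $v$ and $b\in N\sm M_v$ independent over $M_v$ from each finite union of models $M_w$. But $b$ lies in some $N_s$ of the original decomposition with $M_v\le N_s$. By Lemma \ref{constr}(2), it is isolated over such a finite union containing $M_v$, say by $B$. Choose $b'\in M_v$ with $b'\equiv_Bb$. Then $b'\equiv_{b'}b$, so $b=b'$, a contradiction.

Finally, an isomorphism of trees of models extends to the $N_s$ by induction on $|s|$, by $(A_n)$ and the uniqueness of atomic models.
\end{proof}

\begin{cor}\label{count}
If $\Ks$ is shallow with NDOP, there is $\gamma<(2^\theta)^+$ such that every decomposition tree is well-founded of rank at most $\gamma$. Moreover $I(\aleph_\alpha,\Ks)\le\beth_{\gamma+1}(|\alpha|+2^\theta)$.
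\end{cor}
\begin{proof}
Consider the triples $(M,M[a],a)$ with $[a/M]$ regular. Call $(N,N[b],b)$ a successor of $(M,N,a)$ if $[b/N]\perp M$. By shallowness this relation has a rank function. It is invariant under isomorphism, so its range is an ordinal $\gamma<(2^\theta)^+$. This bounds the ranks of the trees.

Let $\rho=|\alpha|+2^\theta$. We claim that over a given root model there are at most $\beth_{\beta+1}(\rho)$ isomorphism types of trees of models with rank at most $\beta$ and at most $\aleph_\alpha$ nodes. By induction, there are at most $\beth_\beta(\rho)$ possibilities for a child of the root together with the tree above it. The tree is determined by how often each possibility occurs, which proves the claim. Now apply Theorem \ref{structure}.
\end{proof}

\section{Nonstructure}

Isomorphisms between models are tacitly extended to automorphisms of $\C$. When we compare two constructions, primes mark the objects of the second.

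\begin{thm}\label{deep}
If $\Ks$ is deep, then $I(\lambda,\Ks)=2^\lambda$ for all $\lambda\ge\theta^{++}$.
\end{thm}
\begin{proof}
Given $Z\sub\lambda$, put $\nu_\beta=\lambda$ for $\beta\in Z\cup\{\lambda\}$, and $\nu_\beta=|\beta|+\theta^+<\lambda$ for the other $\beta<\lambda$. Form a tree of size $\lambda$ as follows. The root has label $\lambda$. A node with label $\beta$ has $\nu_\beta$ children of each label $\beta'<\beta$, and $\nu_\beta$ unlabelled children, which are leaves.

Take a construction on this tree in which the models along each branch are copies of an initial segment of a chain witnessing deepness. For a node $w$ of height $n$, let $q_w$ be the copy of $[a_n/M_n]$ based in $M_w$. The children of $w$ are obtained by realizing $q_w$. By Lemmas \ref{constr}(1) and \ref{regular}(3), $q_w\perp M_v$ whenever $w\not\le v$. So the $q_w$ are pairwise orthogonal. By Lemma \ref{dim}, the classes of dimension $>\theta$ are exactly those of the $q_w$ with $w$ labelled, and label $\beta$ gives dimension $\nu_\beta$.

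Let $f$ be an isomorphism from the model for $Z$ onto the model for $Z'$. It induces a bijection $h$ between the labelled nodes, with $f(q_w)\not\perp q'_{h(w)}$.

\underline{Claim.} For each labelled $v$, all but $\theta$ of its labelled children $w$ satisfy $h(w)>h(v)$.

\underline{Proof of claim.} Choose $V'$ and $V$ of size at most $\theta$ with $\langle v\rangle\sub V$ and $fM_v\le N'(V')\le fN(V)$. Let $w\notin V$ be a labelled child of $v$. Then $f(a_w)$ realizes $f(q_v)$ over $N'(V')$.

Suppose $h(w)\not>h(v)$. No step in $\langle h(w)\rangle$ is a child of $h(v)$, so $f(q_v)$ is orthogonal to all these steps. By Lemma \ref{constr}, $f(a_w)$ realizes $f(q_v)$ over $C=N'(V'\cup\langle h(w)\rangle)$. By domination $fM_w\ind_{fM_v}C$, and so $f(q_w)\perp C$. This is impossible, as $q'_{h(w)}$ is based in $C$. $\dagger_{\text{Claim}}$

By induction on labels, the claim shows that the label of $h(v)$ is at least that of $v$. The same holds for $h^{-1}$, so $h$ preserves labels. Comparing dimensions gives $\nu_\beta=\nu'_\beta$ for all $\beta$, so $Z=Z'$.
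\end{proof}

\begin{thm}\label{dop}
If $\Ks$ has DOP, then $I(\lambda,\Ks)=2^\lambda$ for all $\lambda\ge\theta^{++}$.
\end{thm}
\begin{proof}
Let $M_0,M_1,M_2,M_3,p$ witness DOP. Suppose $(A,B)$ is the image of $(M_1,M_2)$ under a given elementary map. An \emph{$(A,B)$-type} is an image of $p$ under an automorphism extending that map. Such a type has a base isolated over $AB$. So Lemmas \ref{isol}(1) and \ref{regular}(3) give:
\begin{itemize}
\item[$(\dagger)$] Every $(A,B)$-type is orthogonal to each $C\in\Sat$ with $A\le C$ and $C\ind_{A\cap B}B$. The same holds with $A$ and $B$ exchanged.
\end{itemize}

\emph{The models.} Let $\Lambda=\{\lambda\}$ if $\lambda$ is regular. Otherwise let $\Lambda$ be the set of regular cardinals in $[\theta^{++},\lambda)$. For each $\nu\in\Lambda$ choose a set $S_\nu\sub\nu$ of ordinals of cofinality $\theta^+$. Form a bipartite graph $G_\nu$ on vertices $x_i$ $(i<\nu)$ and $y_\delta$ $(\delta\in S_\nu)$. Join $y_\delta$ to the $x_i$ with $i$ in a fixed cofinal subset of $\delta$ of order type $\theta^+$. The graphs are taken to be disjoint.

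Let $W$ consist of all the vertices, as minimal elements, together with $\nu$ elements directly above each edge $e$ of $G_\nu$. Take a construction on $W$ with $N_\emptyset=M_0$, with copies of $M_1$ at the $x_i$, and with copies of $M_2$ at the $y_\delta$. For each edge $e$, the model $N_e$ is a copy of $M_3$ over these identifications. Let $p_e$ be the corresponding copy of $p$. Let each step above $e$ have the form $N_e[a]$ with $[a/N_e]=p_e$.

If $e\not\sub s$, then $p_e\perp N_s$ by Lemma \ref{regular}(3). So the $p_e$ are orthogonal to $M_0$ and to each other. By stability and Lemma \ref{regular}(4), at most $\theta$ regular classes are nonorthogonal to $M_0$. Apart from those, Lemma \ref{dim} shows that the classes of dimension $\nu\in\Lambda$ are exactly those of the $p_e$ with $e$ in $G_\nu$.

\emph{The invariant.} Let $f$ be an isomorphism between the models for $(S_\nu)$ and $(S'_\nu)$, and fix $\nu\in\Lambda$. We show that $S_\nu\sm S'_\nu$ is nonstationary. This is enough: by Solovay's splitting theorem there are $2^\nu$ choices of $S_\nu$ modulo nonstationary sets, and $\prod_{\nu\in\Lambda}2^\nu=2^\lambda$.

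After discarding at most $\theta$ edges on each side, $f$ induces a bijection $h$ from the edges of $G_\nu$ to those of $G'_\nu$, with $f(p_e)\not\perp p'_{h(e)}$. Suppose $S_\nu\sm S'_\nu$ is stationary. Take an elementary submodel $X$ of a large $H(\Omega)$ containing $f$, $h$ and both constructions, with $\theta\sub X$ and $X\cap\nu=\delta\in S_\nu\sm S'_\nu$.

Put $B=fM_{y_\delta}$. Choose $V_1\sub W'$ and $V_2\sub W$ of size at most $\theta$, with $y_\delta\in V_2$ and $B\le N'(V_1)\le fN(V_2)$. There are $\theta^+$ neighbors $x_i\notin V_2$ of $y_\delta$ for which $e=h(\{x_i,y_\delta\})$ is defined. Fix one, and put $A=fM_{x_i}$. As $x_i\in X$, we have $A\le N'(V_3)$ for some $V_3\sub X$ of size at most $\theta$.

\underline{Claim.} $e\sub V_1\cup X$.

\underline{Proof of claim.} Let $\Pi$ be the class of regular types nonorthogonal to some $(A,B)$-type. Then $p'_e\in\Pi$. By $(\dagger)$, applied to $fN(V_2)$, no member of $\Pi$ is based in $N'(V_1)$. Nor is any based in $M'_v$ for a vertex $v\in X$. Indeed $M'_v\le fN(V)$ for some $V\sub X$ of size at most $\theta$ containing $x_i$, and $y_\delta\notin X$, so $(\dagger)$ applies again.

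Let $B_0\sub AB$ isolate a base of an $(A,B)$-type. By Lemma \ref{short}, conjugates of this base over $B_0$ are conjugates over $AB$. So $\Pi$ is invariant under the automorphisms fixing $B_0$.

Suppose $e=\{v,v'\}$ with $v\notin V_1\cup X$. Then $M'_v\ind_{M_0}N'(V_1\cup V_3\cup\{v'\})$. Let $p'_e$ be based on $E$, isolated over $M'_vM'_{v'}$ by $B_1$. The model $M'_{v'}$ approximates $B_0$ over $B_1$, so $\tp(E/B_1)$ has only one extension to $B_1B_0$. By the same independence, there is an automorphism $g$ that fixes $B_0$ and $B_1\cap M'_{v'}$ and moves $B_1\cap M'_v$ into $M_0$.

Choose $E'\sub M'_{v'}$ with $E'\equiv_{gB_1}gE$. Then $E'\equiv_{B_0}E$. So $\Pi$ has a member based on $E'$, and therefore $v'\notin V_1\cup X$. But then $M'_{v'}\ind_{M_0}B_0$, and we can move $E'$ into $M_0\le N'(V_1)$ over $B_0$. This is a contradiction. $\dagger_{\text{Claim}}$

Write $e=\{x_j,y_\epsilon\}$, where $j<\epsilon\in S'_\nu$. If $\epsilon<\delta$, then $e\in X$, so $h^{-1}(e)\in X$ and $\delta\in X$, which is false. Also $\epsilon\ne\delta$. Hence $\epsilon>\delta$. By the claim, $y_\epsilon\in V_1$, and either $x_j\in V_1$ or $j<\delta$. Each such $y_\epsilon$ has at most $\theta$ neighbors $x_j$ with $j<\delta$. So there are at most $\theta$ possibilities for $e$, although the $\theta^+$ choices of $x_i$ give distinct edges.
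\end{proof}

\section{Summary}

We collect the results, repeating the global hypothesis.

\begin{thm}\label{main}
Let $\K$ be a tame superstable AEC with a monster model. There is a cardinal $\theta$ such that exactly one of the following holds.
\begin{enumerate}
\item $\Ks$ has DOP or is deep. Then $I(\lambda,\Ks)=2^\lambda$ for every $\lambda\ge\theta^{++}$.
\item $\Ks$ has NDOP and is shallow. Then there is $\gamma<(2^\theta)^+$ such that every $\theta$-saturated model is prime and minimal over a decomposition tree of rank at most $\gamma$. The tree determines the model up to isomorphism, and
\[
I(\aleph_\alpha,\Ks)\le\beth_{\gamma+1}(|\alpha|+2^\theta)\quad\text{for all }\alpha.
\]
\end{enumerate}
\end{thm}
\begin{proof}
Combine Theorems \ref{structure}, \ref{deep} and \ref{dop} with Corollary \ref{count}.
\end{proof}

\begin{cor}\label{few}
Let $\theta=\aleph_\beta$. Either $\Ks$ is categorical in every $\lambda\ge\theta$, or $I(\aleph_{\beta+\alpha},\Ks)\ge|\alpha|$ for all $\alpha$.
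\end{cor}
\begin{proof}
Suppose no two regular types are orthogonal. Then NDOP holds. Fix $M\in\Sat$ and a regular $q$ based in $M$. In the proof of Theorem \ref{structure} we may start from a copy of $M$, and always add a child of the root realizing the copy of $q$. So a model of size $\lambda>\theta$ is determined by $\lambda$.

Otherwise let $p\perp q$ be regular and based in $M$. For $\theta<\nu\le\lambda$, take a construction over $M$ on an antichain, with $\lambda$ steps realizing $p$ and $\nu$ steps realizing $q$. By Lemma \ref{dim}, the least dimension above $\theta$ in the resulting model is $\nu$.
\end{proof}

\begin{remark}
Let $\K$ be an $\LS(\K)$-tame AEC with amalgamation and arbitrarily large models, categorical in some $\lambda>\LS(\K)$. Put $H_1=\beth_{(2^{\LS(\K)})^+}$. By \cite[Section 7 and Theorem 9.8]{Va17}, we may assume Hypothesis \ref{hyp}, and $\K$ is categorical in $H_1$ and in a proper class of cardinals. So all large models are $\theta$-saturated, and Corollary \ref{few} gives categoricity in all large successors. By \cite[Corollary 10.3]{Va17}, $\K$ is categorical in every $\lambda'\ge\min(\lambda,H_1)$.
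\end{remark}

\begin{question}
If $\K$ is $\LS(\K)$-tame and $\LS(\K)$-superstable, does Theorem \ref{main} hold with some $\theta<H_1$?
\end{question}

\begin{thebibliography}{OAI26}

\bibitem[Bal09]{Ba} J.~T. Baldwin, \emph{Categoricity}, University Lecture Series 50, American Mathematical Society, 2009.

\bibitem[BG17]{BG} W.~Boney and R.~Grossberg, \emph{Forking in short and tame abstract elementary classes}, Ann. Pure Appl. Logic 168 (2017).

\bibitem[BV17]{BV} W.~Boney and S.~Vasey, \emph{Chains of saturated models in AECs}, Arch. Math. Logic 56 (2017).

\bibitem[GH89]{GH} R.~Grossberg and B.~Hart, \emph{The classification of excellent classes}, J. Symbolic Logic 54 (1989).

\bibitem[GL05]{GL} R.~Grossberg and O.~Lessmann, \emph{Abstract decomposition theorem and applications}, Contemp. Math. 380 (2005).

\bibitem[GV17]{GV} R.~Grossberg and S.~Vasey, \emph{Equivalent definitions of superstability in tame abstract elementary classes}, J. Symbolic Logic 82 (2017).

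\bibitem[HS01]{HS} T.~Hyttinen and S.~Shelah, \emph{Main gap for locally saturated elementary submodels of a homogeneous structure}, J. Symbolic Logic 66 (2001).

\bibitem[MS90]{MS} M.~Makkai and S.~Shelah, \emph{Categoricity of theories in $L_{\kappa\omega}$, with $\kappa$ a compact cardinal}, Ann. Pure Appl. Logic 47 (1990).

\bibitem[OAI26]{OAI} OpenAI, \emph{Eventual categoricity for abstract elementary classes}, preprint, September 2026, \url{https://github.com/openai/math}.

\bibitem[She82]{Sh82} S.~Shelah, \emph{The spectrum problem I: $\aleph_\epsilon$-saturated models, the main gap}, Israel J. Math. 43 (1982).

\bibitem[She83]{Sh83} S.~Shelah, \emph{Classification theory for non-elementary classes I}, Parts A and B, Israel J. Math. 46 (1983).

\bibitem[She90]{Sh90} S.~Shelah, \emph{Classification theory and the number of non-isomorphic models}, 2nd ed., North-Holland, 1990.

\bibitem[She99]{Sh99} S.~Shelah, \emph{Categoricity for abstract classes with amalgamation}, Ann. Pure Appl. Logic 98 (1999).

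\bibitem[She09]{Sh09} S.~Shelah, \emph{Classification theory for abstract elementary classes}, Studies in Logic 18, College Publications, 2009.

\bibitem[SV24]{SV} S.~Shelah and S.~Vasey, \emph{Categoricity and multidimensional diagrams}, J. Eur. Math. Soc. 26 (2024), 2301--2372.

\bibitem[Vas17]{Va17} S.~Vasey, \emph{Downward categoricity from a successor inside a good frame}, Ann. Pure Appl. Logic 168 (2017).

\bibitem[Vas18]{Va18} S.~Vasey, \emph{Toward a stability theory of tame abstract elementary classes}, J. Math. Log. 18 (2018), 1850009.

\end{thebibliography}

\end{document}
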